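\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bpi}{\boldsymbol{\pi}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[Brascamp-Lieb inequalities without convexity]{Reflections, Brascamp-Lieb inequalities without convexity and localization of random surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every symmetric nearest-neighbour model on $\Z^d$, $d\geq2$, has a Gibbs measure whose linear statistics satisfy a Brascamp-Lieb type inequality. The interaction need not be convex, smooth, weak or positive-definite. In each dimension $d\geq 3$ we deduce three results. Random surfaces with an arbitrary even potential, bounded from below and subject to a moment condition, are localized in infinite volume, as predicted by Brascamp, Lieb and Lebowitz. Uniform graph homomorphisms into $\Z$ have bounded variance, and proper $3$-colourings have long-range order. Finally, $O(N)$ models with a general ferromagnetic interaction break their symmetry at low temperature.
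\end{abstract}

\maketitle

\section{Introduction}

For a probability measure $\mu$ with density proportional to $e^{-V}$, the inequality of Brascamp and Lieb \cite{BL} reads
$$
\Var_\mu(F)\leq\int(\nabla F)^T\,(\nabla^2V)^{-1}\,\nabla F\,d\mu ,
$$
provided $\nabla^2V$ is positive-definite. A long-standing question is what remains of it when convexity degenerates or fails. Bonnefont and Joulin \cite{BJ}, continuing their work with Arnaudon \cite{ABJ}, approach this question through intertwinings, and improve the bound under finitely many orthogonality conditions. Their test case is a product measure perturbed by a nearest-neighbour interaction, and it requires a small coupling constant. For convex $V$, the recent solution of the KLS conjecture, see \cite{BKL}, reduces the spectral gap to the variance of linear functions. For strongly coupled lattice systems, however, this variance is itself the main unknown.

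The problem is as old as the inequality. In 1975, Brascamp, Lieb and Lebowitz \cite{BLL} considered the random surface on $\Z^d$ with energy
\begin{equation}\label{eq:surface}
V(\phi)=\sum_{x\sim y}U(\phi_x-\phi_y),
\end{equation}
where $U$ is even and the sum runs over the edges. If $U''\geq\kappa>0$, the inequality gives
\begin{equation}\label{eq:classical}
\Var_\mu\Big(\sum_xh_x\phi_x\Big)\leq\frac1{2d\kappa}\;h^T(I-P)^{-1}h ,
\end{equation}
where $P$ is the transition operator of the simple random walk. Hence for $d\geq3$ the surface is \emph{localized}: its fluctuations stay bounded in infinite volume. They conjectured that this holds for essentially every $U$.

Localization has since been proved for certain perturbations of uniformly convex potentials \cite{BLL,CD}, and for classes of degenerate convex potentials by Magazinov and Peled \cite{MP} and Dario \cite{Dario}. The most general result we know is due to Sellke \cite{Sellke}, who assumes $U'(t)\geq\min(\ve t,(1+\ve)/t)$ for $t>0$. For integer heights, special potentials such as $t^2$ and $|t|$ are classical, see \cite{BFL}. Homomorphisms and Lipschitz functions were treated by Peled \cite{Peled} in sufficiently high dimension. As far as we know, the question was open on $\Z^3$ for general non-monotone potentials, for the hammock potential of \cite{BLL} ($U=0$ on $[-1,1]$ and $+\infty$ elsewhere), and for homomorphisms.

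We prove that \eqref{eq:classical} survives with no convexity at all. Every symmetric nearest-neighbour model, with spins $\sigma_x$ in an arbitrary space, has a translation-invariant Gibbs measure $\mu$ such that
\begin{equation}\label{eq:intro}
\Var_\mu\Big(\sum_xh_xf(\sigma_x)\Big)\leq C_d\;\mu\big[(f(\sigma_{e_1})-f(\sigma_0))^2\big]\;h^T(I-P^2)^{-1}h
\end{equation}
for every observable $f$ and every $h$ orthogonal to the constant and to the alternating function. The constant $C_d$ depends only on $d$. For each $d\geq3$ this has the following consequences.
\begin{itemize}
\item The model \eqref{eq:surface}, with real or integer heights, has a translation-invariant Gibbs measure of finite variance whenever $e^{-U}$ is bounded and has enough moments (Theorem \ref{theo:surface}).
\item Uniform homomorphisms with zero boundary values have bounded variance, and uniform proper $3$-colourings have long-range order (Theorem \ref{theo:hom}). This order was predicted by Koteck\'y \cite{Kot} and proved for large $d$ in \cite{Peled,GKRS}.
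\item The symmetry breaking theorem of Fr\"ohlich, Simon and Spencer \cite{FSS} extends to general ferromagnetic interactions and to hard constraints (Theorem \ref{theo:ON}).
\end{itemize}
One limitation should be stated. For general $U$ we prove localization in infinite volume, and on large tori uniformly in a vanishing mass. We obtain the bound in finite massless domains with zero boundary values only for homomorphisms.

Inequality \eqref{eq:intro} is an infrared bound. The usual proof of such bounds \cite{FSS,FILS} reflects through the midpoints of edges and needs a Gaussian factor in the interaction. We reflect only through sites, which is possible for every nearest-neighbour model, but we use diagonal mirrors as well as coordinate ones. The spectral representation attached to a mirror is classical. Aizenman and Duminil-Copin \cite[Section 5]{ADC} combined its coordinate and diagonal versions in their sliding-scale infrared bound for Ising and $\phi^4$ models, which is the closest precedent for our method. We observe that these representations alone force \eqref{eq:intro}. The main obstacle is that the two kinds of mirrors require different tori, whose limits may be different Gibbs measures. We overcome it with a vanishing long-range perturbation, which lets reflection positivity pass from one torus to another through the pressure. Selecting states by perturbing the pressure is an old idea, see \cite{Israel}.

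Section \ref{sect:prelim} introduces the models and two lemmas on reflections. Section \ref{sect:BL} contains the proof of \eqref{eq:intro}, and Section \ref{sect:ex} the three applications.

\section{Preliminaries}\label{sect:prelim}

\subsection{Basic material}
Throughout, $d\geq2$, and $C_d$ denotes constants depending only on $d$. A \emph{model} consists of a standard Borel probability space $(S,\rho)$ and a symmetric measurable weight $w:S\times S\to[0,1]$ with $\iint w\,d\rho\,d\rho>0$. If $\Lambda$ is a finite subset of $\Z^d$, or one of the bipartite tori defined below, we set
$$
\gamma_\Lambda(d\sigma)=\prod_{x\sim y\text{ in }\Lambda}w(\sigma_x,\sigma_y)\;\rho^\Lambda(d\sigma),\qquad Z_\Lambda=\gamma_\Lambda(S^\Lambda).
$$
Comparing with a complete bipartite graph and using Jensen's inequality twice gives $Z_\Lambda\geq(\iint w\,d\rho\,d\rho)^{|\Lambda|^2}>0$. We write $Q_\ell=\{0,\dots,\ell\}^d$.

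For finite $\Lambda\subset\Z^d$, let $W_\Lambda$ be the product of the weights of the edges meeting $\Lambda$, and let
$$
\pi_\Lambda F=\frac{\int F\,W_\Lambda\,d\rho^\Lambda}{\int W_\Lambda\,d\rho^\Lambda},\qquad\text{with }0/0=0 .
$$
A probability measure $\mu$ on $S^{\Z^d}$ is a \emph{Gibbs measure} if $\mu(\pi_\Lambda F)=\mu(F)$ for all $\Lambda$ and all bounded measurable $F$ depending on finitely many spins. We say that $\mu_n\to\mu$ \emph{locally} if $\mu_n(F)\to\mu(F)$ for all such $F$.

We will use the following compactness criterion. Suppose that for each cube $Q$ there is $C_Q$ such that, for all large $n$,
\begin{equation}\label{eq:compact}
t\,\mu_n(A)\leq C_Q+\log\big(1+e^t\rho^Q(A)\big),\qquad t>0,\quad A\subset S^Q .
\end{equation}
Taking $e^t=1/\rho^Q(A)$ shows that the marginals on $Q$ have uniformly integrable densities with respect to $\rho^Q$. By the Dunford-Pettis and Kolmogorov theorems, a subsequence then converges locally.

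We also need long-range perturbations. Enumerate as $(f_j)_{j\geq1}$ the simple functions $S\to[-1,1]\cap\mathbb Q$ built on a countable generating algebra of $S$. Their scalar multiples are dense in $L^2$ of every probability measure on $S$. A \emph{kernel} is a real, even, summable function on $\Z^d$. An \emph{interaction} is a sequence of kernels $\bJ=(J_j)$ with $\|\bJ\|=\sum_j\|J_j\|_1<\infty$. We put
$$
H^{\bJ}_\Lambda(\sigma)=\sum_j\sum_{x,y\in\Lambda}J_j(y-x)f_j(\sigma_x)f_j(\sigma_y),\qquad
Z^{\bJ}_\Lambda=\int e^{H^{\bJ}_\Lambda}d\gamma_\Lambda,\qquad
\mu^{\bJ}_\Lambda=\frac{e^{H^{\bJ}_\Lambda}\gamma_\Lambda}{Z^{\bJ}_\Lambda}.
$$
Configurations on a torus $T$ are identified with periodic configurations on $\Z^d$. In $H_T^{\bJ}$, the site $x$ runs over a fundamental domain and $y$ over all of $\Z^d$. In both cases $|H^{\bJ}_\Lambda|\leq\|\bJ\|\,|\Lambda|$.

\subsection{Reflections}
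The \emph{roots} are the vectors $\pm e_i$ and $\pm e_i\pm e_j$, $i\neq j$. For a root $v$, the reflection
$$
\theta_vx=x-2(x\cdot v)\,v/|v|^2
$$
is an automorphism of $\Z^d$, and the integer $x\cdot v$ changes by at most $1$ along an edge. When $v$ is fixed we write $\theta=\theta_v$ and $\theta F(\sigma)=F(\sigma\circ\theta)$, and $x'$ is the orthogonal projection of $x$ on $v^\perp$.

A \emph{frame} is an orthogonal basis $(v_1,\dots,v_d)$ made of roots. Every root belongs to a frame, and the standard frame is $(e_1,\dots,e_d)$. The group generated by the $\theta_{v_i}$ is the \emph{frame group}. To a frame and to $L\geq2$ we attach a box and a torus:
$$
B_L=\{x\in\Z^d:0\leq x\cdot v_i\leq L|v_i|^2\text{ for all }i\},\qquad T_L=\Z^d/\Gamma,\quad\Gamma=2L\sum_i\Z v_i .
$$
For $v$ in the frame, $x\cdot v$ is defined on $T=T_L$ modulo $2L|v|^2$. Let $T^+=\{0\leq x\cdot v\leq L|v|^2\}$. The \emph{mirror} $M=T^+\cap\theta T^+$ is fixed pointwise by $\theta$, and each edge lies in $T^+$ or in $\theta T^+$. If $F$ is bounded and depends only on the spins in $T^+$, then
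\begin{equation}\label{eq:CS}
\int F\,\theta F\,d\rho^T=\int\Big(\int F\,d\rho^{T^+\setminus M}\Big)^2d\rho^M\geq\Big(\int F\,d\rho^T\Big)^2 .
\end{equation}

A kernel $J$ is \emph{$v$-admissible} if $J\circ\theta=J$ and the matrix $J(x-\theta y)$ is positive semi-definite on $\{x\in\Z^d:x\cdot v>0\}$. The next lemma is the standard criterion for reflection positivity \cite{FILS}, written for our tori.

\begin{lemme}\label{lemme:RP}
If $v$ belongs to the frame of $T$ and every $J_j$ is $v$-admissible, then $\mu^{\bJ}_T(F\,\theta F)\geq0$ for every bounded real $F$ depending on the spins in $T^+$.
\end{lemme}

\begin{proof}
Give half of each term supported in $M$ to each side. The density of $\mu^{\bJ}_T$ with respect to $\rho^T$ then takes the form
$$
A\;\theta A\;\exp\Big(2\sum_j\sum_{x,y\in T^+\setminus M}N_j(x,y)f_j(\sigma_x)f_j(\sigma_{\theta y})\Big),
$$
where $A$ depends on $T^+$ only and $N_j(x,y)=\sum_{z\in\Gamma}J_j(x-\theta y+z)$.

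Choose representatives with $0<x\cdot v<L|v|^2$, and write $z=2Lnv+z'$ with $z'\in\Gamma\cap v^\perp$. For fixed $n$, the sum over $z'$ is the limit of
$$
\frac1{|R|}\sum_{a,b\in R}J_j\big((x+Lnv+a)-\theta(y+Lnv+b)\big)
$$
along large boxes $R$ of the lattice $\Gamma\cap v^\perp$. The points $x+Lnv+a$ all lie strictly on one side of $v^\perp$, so this matrix is positive semi-definite. Hence so is $N_j$. The exponent is therefore a normally convergent sum $\sum_\alpha g_\alpha\,\theta g_\alpha$, with each $g_\alpha$ depending on $T^+$. It remains to expand the exponential and to apply \eqref{eq:CS} to each term.
\end{proof}

The second lemma says that all these tori have the same pressure, even when $w$ vanishes somewhere.

\begin{lemme}\label{lemme:pressure}
For every interaction, $p(\bJ)=\lim_L|B_L|^{-1}\log Z^{\bJ}_{B_L}$ exists, is finite and does not depend on the frame. For every frame,
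$$
\limsup_L|T_L|^{-1}\log Z^{\bJ}_{T_L}\leq p(\bJ),
$$
and this sequence converges to $p(\bJ)$ if the $J_j$ are invariant under the frame group. Finally, $p:=p(0)\geq\ell^{-d}\log Z_{Q_\ell}$ for all $\ell\geq1$.
\end{lemme}

\begin{proof}
Let $\Lambda_L$ be the boxes or the tori of one frame, and $B_\ell$ the boxes of any frame. As $L\to\infty$, disjoint translates of $B_\ell$ can cover a proportion of $\Lambda_L$ tending to some $\alpha_\ell=1-O(1/\ell)$. Bound by $1$ the weights of the edges not contained in one translate. Then discard the terms of $H^{\bJ}$ not contained in one translate. Since $\|\bJ\|<\infty$, this gives
$$
\limsup_L|\Lambda_L|^{-1}\log Z^{\bJ}_{\Lambda_L}\leq\alpha_\ell\,|B_\ell|^{-1}\log Z^{\bJ}_{B_\ell}+\eta_\ell,\qquad\eta_\ell\to0 .
$$
Taking the lower limit in $\ell$ proves that $p(\bJ)\in[-\infty,\infty)$ exists and is independent of the frame. It also proves the upper bound for tori.

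Assume now the invariance, and let $F$ be the density of $e^{H^{\bJ}_{B_L}}\gamma_{B_L}$ with respect to $\rho^{B_L}$. The $2^d$ images $gB_L$ under the frame group cover all edges of $T_L$, and they overlap in $O(L^{d-1})$ sites. As $w\leq1$,
$$
Z^{\bJ}_{T_L}\geq e^{-o(L^d)}\int\prod_gF(\sigma\circ g)\,d\rho^{T_L}\geq e^{-o(L^d)}\big(Z^{\bJ}_{B_L}\big)^{2^d}.
$$
The last step applies \eqref{eq:CS} for $v_1,\dots,v_d$ in turn. Since $|T_L|\sim2^d|B_L|$, the convergence follows.

Reflecting $Q_\ell$ in its faces gives in the same way $Z_{Q_{2\ell}}\geq Z_{Q_\ell}^{2^d}$. Iteration yields the last assertion. In particular $p(\bJ)\geq p-\|\bJ\|>-\infty$.
\end{proof}

\section{Spectral estimates and Brascamp-Lieb inequalities}\label{sect:BL}

\subsection{A spectral estimate}
Let $G:\Z^d\to\R$ be positive-definite, so that $G(x)=\int e^{ik\cdot x}d\nu(k)$ for a finite measure $\nu$ on $(\R/2\pi\Z)^d$. We call $G$ \emph{mirror positive} if, for every root $v$, we have $G\circ\theta_v=G$ and the matrix $G(x-\theta_vy)$ is positive semi-definite on $\{x\in\Z^d:x\cdot v\geq0\}$. Set $\widehat P(k)=d^{-1}\sum_i\cos k_i$ and $\bpi=(\pi,\dots,\pi)$.

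\begin{prop}\label{prop:spectral}
Let $G$ be mirror positive and $D=2(G(0)-G(e_1))$. Outside $\{0,\bpi\}$, the measure $\nu$ has a continuous density $g$, and
$$
g(k)\leq\frac{C_d\,D}{1-\widehat P(k)^2}.
$$
\end{prop}

\begin{proof}
By symmetry,
\begin{equation}\label{eq:sumrule}
\int(1-\widehat P)\,d\nu=D/2 .
\end{equation}
From now on we view $\nu$ as a periodic measure on $\R^d$.

\emph{Step 1: one mirror.} Fix a root $v$ and write $k=sv+q$ with $q\in v^\perp$. For $0\leq\beta\in C_c^\infty(v^\perp)$, let $\nu_\beta$ be the image of $\beta(q)\nu$ under $k\mapsto s$. As a distribution, $\nu=(2\pi)^{-d}\sum_xG(x)e^{-ik\cdot x}$. So $\nu_\beta$ is a positive multiple of $\sum_{n\in\Z}c_ne^{-ins}$, where
$$
c_n=\sum_{x\cdot v=n}G(x)\,\widehat\beta(x'),\qquad\widehat\beta(x')=\int\beta(q)e^{-iq\cdot x'}dq .
$$
The sequence $(c_n)$ is bounded, even and real. By Schur's product theorem, the matrix $N(x,y)=G(x-\theta y)\widehat\beta(x'-y')$ is positive semi-definite on $\{x\cdot v\geq0\}$. Pick $e\in\Z^d$ with $e\cdot v=1$. Along large boxes $R$ of $\Z^d\cap v^\perp$,
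$$
c_{n+m}=\lim_R\frac1{|R|}\sum_{a,b\in R}N(ne+a,me+b),\qquad n,m\geq0 .
$$
The Hankel matrix $(c_{n+m})$ is thus positive semi-definite. By Hamburger's theorem, $c_n=\int\lambda^{|n|}d\tau(\lambda)$ for a positive measure $\tau$, which is carried by $[-1,1]$ because $(c_n)$ is bounded.

The points $\lambda=\pm1$ contribute only atoms on $\pi\Z$. Hence on $(0,\pi)$ the measure $\nu_\beta$ is a positive mixture of the densities
$$
P_\lambda(s)=\frac{1-\lambda^2}{1+\lambda^2-2\lambda\cos s},\qquad-1<\lambda<1 .
$$
On this interval $(1-\cos s)P_\lambda$ is non-decreasing and $(1+\cos s)P_\lambda$ is non-increasing. Since $\beta$ is arbitrary, convolution with product mollifiers shows that, as distributions on $\{0<s<\pi\}$,
\begin{equation}\label{eq:mono}
\partial_v\big((1-\cos s)\,\nu\big)\geq0,\qquad\partial_v\big((1+\cos s)\,\nu\big)\leq0 .
\end{equation}
Expanding the derivatives, and using symmetry and periodicity, we obtain
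\begin{equation}\label{eq:harnack}
|\partial_v\nu|\leq\frac2{|\sin s|}\,\nu\qquad\text{where }s=k\cdot v/|v|^2\notin\pi\Z .
\end{equation}

\emph{Step 2: all mirrors.} Call $v$ \emph{regular at $k$} if $k\cdot v/|v|^2\notin\pi\Z$. We claim that the regular roots span $\R^d$ unless $k\equiv0$ or $k\equiv\bpi$ modulo $2\pi\Z^d$. If some $k_i\notin\pi\Z$, then $e_i$ is regular, and for each $j\neq i$ so is $e_j$ or $e_i+e_j$. Otherwise, for each $i$ there is $j$ with $k_i-k_j\equiv\pi$ modulo $2\pi$, and both $e_i+e_j$ and $e_i-e_j$ are regular. This proves the claim.

By \eqref{eq:harnack}, each such $k$ is the centre of a ball on which $|\partial_i\nu|\leq C\nu$ for all $i$, and on which $1-\widehat P$ is bounded away from $0$. Neither the ball nor $C$ depends on $G$. On a smaller ball, the mollifications $\nu_\eta$ of $\nu$ satisfy $|\nabla\nu_\eta|\leq C'\nu_\eta$, so that $\nu_\eta(a)\leq e^{C'|a-b|}\nu_\eta(b)$. Integrating in $b$ and using \eqref{eq:sumrule} gives $\nu_\eta\leq C''D$ there. The $\nu_\eta$ are then uniformly Lipschitz. Therefore $\nu$ has a continuous density $g$ outside $\{0,\bpi\}$. By compactness, $g\leq C_dD$ outside the two open cubes of half-side $\pi/2$ centred at $0$ and $\bpi$.

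\emph{Step 3: the two singular points.} Let $k\neq0$ lie in the first cube. By symmetry we may assume $k_1=\max_i|k_i|$. Then \eqref{eq:mono} with $v=e_1$ gives
$$
(1-\widehat P(k))\,g(k)\leq(1-\cos k_1)\,g(k)\leq g(\pi/2,k_2,\dots,k_d)\leq C_dD .
$$
In the second cube, the other inequality in \eqref{eq:mono} gives $(1+\widehat P)g\leq C_dD$ in the same way.
\end{proof}

The coordinate mirrors alone would not suffice. The function $G(x)=\lambda^{|x|_1}$, $0<\lambda<1$, has the required positivity for them, but it violates the conclusion as $\lambda\to1$.

\subsection{The Brascamp-Lieb type inequality}
We now construct a Gibbs measure with mirror positive two-point functions. The construction rests on the kernel defined by $K(0)=0$ and
$$
K(x)=\int_0^\infty(4\pi t)^{-d/2}\,e^{-t-|x|^2/4t}\,\frac{dt}t,\qquad x\neq0 .
$$
It is radial and decays exponentially. The key point is that it remains admissible when perturbed in a dense set of directions.

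\begin{lemme}\label{lemme:K}
Let $v$ belong to a frame. Then $K$ is $v$-admissible. Moreover, let $J$ be a finitely supported kernel invariant under the frame group, and let $\delta>0$. There is a kernel $\widetilde J$, invariant under the frame group, such that $\|J-\widetilde J\|_1\leq\delta$ and $K+t\widetilde J$ is $v$-admissible for all small $|t|$.
\end{lemme}

\begin{proof}
Put $r=|x\cdot v|/|v|$ and assume $r>0$. Write the Gaussian factor in $x'$ as a Fourier integral, and use
$$
\int_0^\infty(4\pi t)^{-1/2}e^{-at-r^2/4t}\,\frac{dt}t=\frac{e^{-r\sqrt a}}r=\int_{\sqrt a}^\infty e^{-\omega r}d\omega .
$$
This gives
\begin{equation}\label{eq:K}
K(x)=(2\pi)^{1-d}\int_{v^\perp}\int_{\sqrt{1+|q|^2}}^\infty e^{-\omega r}\,e^{iq\cdot x'}\,d\omega\,dq .
\end{equation}
For $x,y$ in the positive half-space, the integrand at $x-\theta y$ equals $u(x)\overline{u(y)}$, where $u(x)=e^{-\omega r+iq\cdot x'}$. So $K$ is $v$-admissible. The same holds for any kernel represented as in \eqref{eq:K} with a bounded non-negative density.

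Let $\mathcal V$ be the set of $\theta$-invariant kernels $\widetilde J$ such that $K+t\widetilde J$ is $v$-admissible for small $|t|$. It is a vector space, stable under the frame group. It suffices to approximate $J$ by elements of $\mathcal V$, since we may then average over this group.

Let $\Pi$ be the lattice obtained by projecting $\Z^d$ on $v^\perp$. The kernel $J$ is a finite sum of kernels $\mathbf 1_{|x\cdot v|=n}\,b(x')$, with $b$ even and finitely supported on $\Pi$. By Fourier inversion, $b(x')=\int\beta(q)e^{iq\cdot x'}dq$ on $\Pi$, where $\beta$ is real, bounded and supported in some ball $\{|q|\leq R\}$. By \eqref{eq:K}, for every bounded real function $a$ the kernel
$$
b(x')\int_{R+1}^{R+2}a(\omega)\,e^{-\omega|x\cdot v|/|v|}\,d\omega
$$
belongs to $\mathcal V$. Finally, the sequences $n\mapsto\int_{R+1}^{R+2}a(\omega)e^{-\omega n/|v|}d\omega$ are dense in $\ell^1(\Z_{\geq0})$. Indeed, if a bounded sequence $(u_n)$ annihilates them all, then $\sum_nu_nz^n$ vanishes on a subinterval of $(0,1)$, and so $u=0$.
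\end{proof}

We can now state the main result. Given a translation-invariant measure $\mu$ and a real function $f$ with $\mu(f(\sigma_0)^2)<\infty$, we write
$$
G_f(x)=\mu\big(f(\sigma_0)f(\sigma_x)\big),\qquad D(f)=\mu\big[(f(\sigma_{e_1})-f(\sigma_0))^2\big].
$$
A finitely supported $h:\Z^d\to\R$ is \emph{balanced} if $\sum_xh_x=\sum_x(-1)^{|x|_1}h_x=0$. With $\widehat h(k)=\sum_xh_xe^{ik\cdot x}$, we set
$$
h^T(I-P^2)^{-1}h=\int_{[-\pi,\pi]^d}\frac{|\widehat h(k)|^2}{1-\widehat P(k)^2}\,\frac{dk}{(2\pi)^d}.
$$

\begin{theo}\label{theo:main}
Every model has a Gibbs measure $\mu$, invariant under all automorphisms of $\Z^d$, with the following properties.
\begin{enumerate}[(i)]
\item For every $f$ with $\mu(f(\sigma_0)^2)<\infty$, the function $G_f$ is mirror positive, and for every balanced $h$,
\begin{equation}\label{eq:BL}
\Var_\mu\Big(\sum_xh_xf(\sigma_x)\Big)\leq C_d\,D(f)\;h^T(I-P^2)^{-1}h .
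\end{equation}
\item For every cube $Q$ and every measurable $X:S^Q\to\R$ bounded from above or from below,
\begin{equation}\label{eq:equil}
\mu(X)\leq\log\int e^X\,d\gamma_Q-p\,|Q| .
\end{equation}
\end{enumerate}
\end{theo}

\begin{proof}
Let $\bK=(2^{-j}K)_{j\geq1}$, and let $T_L$ be the tori of the standard frame.

\emph{Step 1: transfer of positivity.} Fix $\ve>0$, an index $j$, a root $v$ and a finitely supported real function $c$ on $\{x\cdot v\geq0\}$. Let $G_L$ be the two-point function of $f_j$ under $\mu^{\ve\bK}_{T_L}$. We claim that
\begin{equation}\label{eq:transfer}
\liminf_L\sum_{x,y}c_xc_y\,G_L(x-\theta y)\geq0 .
\end{equation}
Choose a frame containing $v$, with tori $\widetilde T_L$. Let $J$ be the average of $-\sum_{x,y}c_xc_y\mathbf 1_{\{x-\theta y\}}$ over its frame group. For every $G$ invariant under that group,
$$
\langle J,G\rangle:=\sum_zJ(z)G(z)=-\sum_{x,y}c_xc_y\,G(x-\theta y).
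$$
This applies to $G_L$, which is invariant under all signed permutations of the coordinates.

Given $\delta>0$, take $\widetilde J$ from Lemma \ref{lemme:K}, and $t>0$ such that $\ve2^{-j}K+t\widetilde J$ is $v$-admissible. Let $\bJ$ be obtained from $\ve\bK$ by adding $t\widetilde J$ to its $j$-th kernel. Let $\widetilde G_L$ be the two-point function of $f_j$ under $\mu^{\bJ}_{\widetilde T_L}$. Lemma \ref{lemme:RP} with $F=\sum_xc_xf_j(\sigma_x)$ gives $\langle J,\widetilde G_L\rangle\leq0$ for large $L$. As $|\widetilde G_L|\leq1$, it follows that $\langle\widetilde J,\widetilde G_L\rangle\leq\delta$.

Jensen's inequality, applied once on each torus, yields
$$
t\,\langle\widetilde J,G_L\rangle\leq\frac1{|T_L|}\log\frac{Z^{\bJ}_{T_L}}{Z^{\ve\bK}_{T_L}},\qquad
\frac1{|\widetilde T_L|}\log\frac{Z^{\bJ}_{\widetilde T_L}}{Z^{\ve\bK}_{\widetilde T_L}}\leq t\,\langle\widetilde J,\widetilde G_L\rangle\leq t\delta .
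$$
The interaction $\ve\bK$ is invariant under both frame groups, and $\bJ$ is invariant under that of $\widetilde T_L$. Hence Lemma \ref{lemme:pressure} gives
$$
t\,\limsup_L\,\langle\widetilde J,G_L\rangle\leq p(\bJ)-p(\ve\bK)\leq t\delta .
$$
Therefore $\limsup_L\langle J,G_L\rangle\leq2\delta$. Since $\delta$ is arbitrary, \eqref{eq:transfer} follows.

\emph{Step 2: the limit measure.} Enumerate the triples $(j,v,c)$ with $c$ rational. Put $\ve_n=1/n$. Choose $L_n\geq n+1$ so that, for $\ve=\ve_n$ and $L=L_n$, the sum in \eqref{eq:transfer} is at least $-1/n$ for the first $n$ triples. Write $T=T_{L_n}$ and
\begin{equation}\label{eq:approx}
\mu^{(n)}=\mu^{\ve_n\bK}_{T}.
\end{equation}
Let $X$ be bounded on $S^Q$. Place $N\sim|T|/|Q|$ disjoint translates of $Q$ in $T$, and let $X_1,\dots,X_N$ be the corresponding translates of $X$. By Jensen's inequality and $w\leq1$,
$$
N\mu^{(n)}(X)\leq\log\mu^{(n)}\big(e^{\sum_iX_i}\big)\leq N\log\int e^Xd\gamma_Q+2\ve_n\|\bK\|\,|T|-\log Z_T .
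$$
So $\mu^{(n)}$ satisfies \eqref{eq:equil} up to an error which tends to $0$ uniformly in $X$. Taking $X=t\mathbf 1_A$ gives \eqref{eq:compact}. A subsequence thus converges locally to a measure $\mu$, which is invariant under all automorphisms. It satisfies (ii) for bounded $X$, and then in general by truncation.

Under $\mu^{(n)}$, the conditional law of the spins in a finite set $\Lambda$ differs from $\pi_\Lambda$ by a density lying between $\exp(\pm4\ve_n\|\bK\|\,|\Lambda|)$. If $F$ is bounded and local, so is $\pi_\Lambda F$, and we get $\mu(F)=\mu(\pi_\Lambda F)$ in the limit. Hence $\mu$ is a Gibbs measure.

\emph{Step 3: conclusion.} By construction each $G_{f_j}$ is mirror positive. By density in $L^2$, so is every $G_f$. The variance in \eqref{eq:BL} equals $\int|\widehat h|^2d\nu$, where $\nu$ is the spectral measure of $G_f$. Since $\widehat h(0)=\widehat h(\bpi)=0$, Proposition \ref{prop:spectral} gives \eqref{eq:BL}.
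\end{proof}

Let $\bar f$ be the $L^2(\mu)$ limit of the averages $|Q_\ell|^{-1}\sum_{x\in Q_\ell}f(\sigma_x)$, given by the mean ergodic theorem.

\begin{coro}\label{coro}
For the measure $\mu$ of Theorem \ref{theo:main} and every $f$ as in (i),
\begin{align}
\mu\big(f(\sigma_0)^2\big)&\leq\mu(\bar f^{\,2})+C_d\,D(f)&&\text{if }d\geq3,\label{eq:d3}\\
\mu\big[(f(\sigma_x)-f(\sigma_0))^2\big]&\leq C_2\,D(f)\log(2+|x|)&&\text{if }d=2.\label{eq:d2}
\end{align}
\end{coro}

\begin{proof}
We have $\nu(\{0\})=\mu(\bar f^{\,2})$. On $\{0<\|k\|_\infty<\pi/2\}$, the density of $\nu$ is at most $C_dD(f)/|k|^2$. The remaining mass is at most $C_dD(f)$ by \eqref{eq:sumrule}. Integrating $1$ gives \eqref{eq:d3}, and integrating $2(1-\cos(k\cdot x))$ gives \eqref{eq:d2}.
\end{proof}

A few comments on optimality are in order. The Gaussian free field shows that the singularity $|k|^{-2}$ cannot be improved. Both orthogonality conditions on $h$ are needed, because of the ferromagnetic and antiferromagnetic Ising models at low temperature. The same examples show that no such inequality can hold for all functions of the configuration. Phase coexistence occurs even for the surfaces \eqref{eq:surface}, see \cite{BK}.

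\section{Examples}\label{sect:ex}

To use Theorem \ref{theo:main}, one only has to bound the local quantity $D(f)$. For instance, the theorem covers the analogue on $\Z^d$ of the perturbed product measure of \cite{BJ}, where $\rho\propto e^{-|t|^a/a}dt$ and $w=e^{-c|s-t|}$, for all $a,c>0$. We turn to situations in which the confining potential disappears.

\subsection{The case of random surfaces}
Let $S=\R$ or $S=\Z$, and let $dt$ be the Lebesgue or the counting measure. Let $U:S\to[0,+\infty]$ be even and measurable, with
\begin{equation}\label{eq:H}
0<\int(1+|t|^q)\,e^{-U(t)}\,dt<\infty\qquad\text{for some }q>2^d .
\end{equation}
This includes the hammock potential, the potentials $|t|^a$ for $a>0$, and all non-constant even polynomials bounded from below, at every temperature.

The model with mass $m>0$ is given by $w(s,t)=e^{-U(s-t)}$ and $\rho_m=z_m^{-1}e^{-mt^2}dt$. Its spins are denoted by $\phi_x$. We write $\mu_m$ for the measure constructed in Theorem \ref{theo:main}, and $\mu_{L,m}=\gamma_{T_L}/Z_{T_L}$ for the unperturbed measure on the standard torus.

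Gibbs measures of the massless model \eqref{eq:surface} are defined with $dt$ in place of $\rho$. The integrals in $\pi_\Lambda$ remain finite, as one sees by keeping only the edges of a spanning forest rooted outside $\Lambda$.

\begin{theo}\label{theo:surface}
Assume \eqref{eq:H}. There is a constant $C=C(d,U)$ such that the following hold.
\begin{enumerate}[(a)]
\item For every $m\in(0,1]$ and every balanced $h$,
\begin{equation}\label{eq:BLsurface}
\Var_{\mu_m}\Big(\sum_xh_x\phi_x\Big)\leq C\;h^T(I-P^2)^{-1}h .
\end{equation}
If $d=2$, then $\mu_m[(\phi_x-\phi_0)^2]\leq C\log(2+|x|)$.
\item If $d\geq3$, then $\limsup_L\mu_{L,m}(\phi_0^2)\leq C$ for every $m\in(0,1]$.
\item If $d\geq3$, the massless model has a Gibbs measure $\mu_0$ which is invariant under all automorphisms of $\Z^d$ and satisfies both $\mu_0(\phi_0^2)\leq C$ and \eqref{eq:BLsurface}.
\end{enumerate}
\end{theo}

\begin{proof}
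Let $\psi(m)=p+\log z_m$ be the pressure computed with the unnormalized measure $e^{-mt^2}dt$. It is non-increasing in $m$, so $\psi(m)\geq\psi(1)>-\infty$. Inequality \eqref{eq:equil} becomes
\begin{equation}\label{eq:equil2}
\mu_m(X)\leq\log\int e^{X-m\sum_Q\phi_x^2}\prod_{x\sim y\text{ in }Q}e^{-U(\phi_x-\phi_y)}\,d\phi-\psi(m)\,|Q| .
\end{equation}
The choice $Q=\{0\}$, $X=m\phi_0^2/2$ shows that $\mu_m(\phi_0^2)<\infty$.

(a) We bound the gradient by a chessboard argument, as in \cite{MiP}. By Lemma \ref{lemme:RP} and translation invariance, the measures \eqref{eq:approx} are reflection positive for all coordinate mirrors through sites. For such measures the chessboard estimate (\cite{FILS}, see also \cite{Biskup}) states that an event $A$ depending on the spins of $Q_1$ satisfies $\mu^{(n)}(A)^{|T|}\leq\mu^{(n)}(A^*)$. Here $A^*$ is the intersection of the $|T|$ images of $A$ under successive reflections in these mirrors.

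Take $A=\{|\phi_{e_1}-\phi_0|>t\}$. Then $A^*$ requires an increment larger than $t$ in absolute value on every edge of a proportion $\alpha=2^{1-d}$ of the lines parallel to $e_1$. To bound its weight, drop the edges in the other directions and one edge of each line, and keep the mass term at one site of each line. The remaining integral factorizes. Put $I=\int e^{-U}$ and $I_t=\int_{|s|>t}e^{-U}$. Letting $n\to\infty$ and using Lemma \ref{lemme:pressure}, we get
$$
\mu_m(A)\leq e^{-\psi(m)}\,I^{1-\alpha}\,I_t^{\alpha}\leq C\,t^{-q\alpha}.
$$
Since $q\alpha>2$, the quantity $\mu_m[(\phi_{e_1}-\phi_0)^2]$ is bounded uniformly in $m\in(0,1]$. Now (a) follows from \eqref{eq:BL} and \eqref{eq:d2}.

(b) We first control the spatial mean $\bar\phi$. Let $X=2m\big(|\sum_Q\phi_x|-|Q|/2\big)_+$. Then
$$
e^{X-m\sum_Q\phi_x^2}\leq\sum_{a\in\{-1,0,1\}}e^{-m\sum_Q(\phi_x-a)^2}.
$$
Shifting all heights by $a$ preserves $d\phi$ and the increments. Hence $\mu_m(X)\leq\log(3Z_Q)-p|Q|=o(|Q|)$, and so $|\bar\phi|\leq1/2$ almost surely. By \eqref{eq:d3},
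\begin{equation}\label{eq:var}
\mu_m(\phi_0^2)\leq C,\qquad0<m\leq1 .
\end{equation}
Next apply \eqref{eq:equil2} to $\mu_{m/2}$ with $X=-\frac m2\sum_Q\phi_x^2$, and let $Q$ grow. We obtain
\begin{equation}\label{eq:psi}
\psi(m/2)-\psi(m)\leq Cm/2 .
\end{equation}
By Jensen's inequality on $T_L$ and Lemma \ref{lemme:pressure}, the left-hand side is at least $\frac m2\limsup_L\mu_{L,m}(\phi_0^2)$. This proves (b).

(c) Take $X=t\mathbf 1_A-\sum_Q\phi_x^2$ in \eqref{eq:equil2} and use \eqref{eq:var}. This gives \eqref{eq:compact} for the measures $\mu_m$, with reference measure $\rho_1$ and constants independent of $m$. So $\mu_m$ converges locally to some $\mu_0$ along a sequence $m\to0$.

Let $\pi^m_\Lambda$ be the operator $\pi_\Lambda$ at mass $m$, and let $F$ be bounded and local. The functions $\pi_\Lambda^mF$ are uniformly bounded and depend on a fixed finite set of spins. By dominated convergence they tend pointwise to $\pi^0_\Lambda F$. Uniform integrability of the marginal densities gives $\mu_m(|\pi^m_\Lambda F-\pi^0_\Lambda F|)\to0$. Thus $\mu_0$ is a Gibbs measure of the massless model.

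Invariance and \eqref{eq:var} pass to the limit. So does the mirror positivity of $G_f$ for bounded $f$, and by truncation it holds for $f(t)=t$. Proposition \ref{prop:spectral} then gives \eqref{eq:BLsurface}.
\end{proof}

\subsection{The case of homomorphisms and colourings}
Take $S=\Z$, with $U=0$ on $\{\pm1\}$ and $U=+\infty$ elsewhere. Here a correlation inequality carries localization over to finite volume.

Let $\chi(x)\in\{0,1\}$ be the parity of $|x|_1$. A finite set $\Lambda$ is an \emph{even domain} if all its outer neighbours are even. Let $\Hom(\Lambda)$ be the set of $\phi:\Z^d\to\Z$ with $|\phi_x-\phi_y|=1$ on every edge and $\phi=\chi$ outside $\Lambda$. Such a $\phi$ vanishes on the outer neighbours of $\Lambda$. The symbols $\PP_\Lambda$ and $\E_\Lambda$ refer to the uniform measure on $\Hom(\Lambda)$.

Every proper $3$-colouring of $\Z^d$ is the reduction modulo $3$ of a homomorphism, unique up to an additive constant. So if $\Lambda^c$ is connected, $\phi\bmod3$ is a uniform proper colouring equal to $\chi$ outside $\Lambda$. This applies to the even domains $\Delta_n=\{|x|_1\leq2n+1\}$.

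\begin{theo}\label{theo:hom}
Let $d\geq3$. Then $\E_\Lambda\phi_x^2\leq C_d$ for every even domain $\Lambda$ and every $x$. Moreover,
$$
\lim_{n\to\infty}\PP_{\Delta_n}(\phi_0\equiv0\bmod3)>1/3 .
$$
\end{theo}

For $d=2$ the variance is unbounded \cite{CPST}, so the condition on $d$ is sharp.

\begin{proof}
Let $\E_{\Lambda,m}$ and $Z_{\Lambda,m}$ refer to the weights $e^{-m\sum_\Lambda\phi_x^2}$ on $\Hom(\Lambda)$.

\emph{Step 1: monotonicity.} This step is the argument of \cite{BHM}. The non-negative elements $\xi$ of $\Hom(\Lambda)$ form a distributive lattice. Each is the modulus of $2^{k(\xi)}$ homomorphisms, where $k(\xi)$ counts the components of $\{x\in\Lambda:\xi_x>0\}$. This set contains all odd sites of $\Lambda$. Adding an even site to it lowers $k$ by the number of adjacent components minus one, a number which can only decrease as the set of even sites grows. So $k$ is supermodular, and the law of $|\phi|$ satisfies the FKG lattice condition.

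Let $\Lambda\subset\Lambda'$ be even domains. Conditioning on the decreasing event $\{|\phi|=\chi\text{ outside }\Lambda\}$ and using the FKG inequality \cite{FKG}, we get
\begin{equation}\label{eq:FKG}
\E_{\Lambda,m}F(|\phi|)\leq\E_{\Lambda',m}F(|\phi|)\qquad\text{for $F$ increasing and }m\geq0 .
\end{equation}

\emph{Step 2: the pressure.} Let $\Lambda_\ell$ be the even domain formed by $Q_\ell$ and its odd neighbours. We claim that $|\Lambda_\ell|^{-1}\log Z_{\Lambda_\ell,m}\to\psi(m)$ for $m>0$. The upper bound follows by restricting $\phi$ to $Q_\ell$, a map which is at most $2^{|\Lambda_\ell\setminus Q_\ell|}$-to-one.

For the lower bound, let $\psi_R(m)$ be the pressure for the weight $w\mathbf 1_{|s|,|t|\leq R}$, where $R\geq1$. The last assertion of Lemma \ref{lemme:pressure}, applied to this weight, shows that $\psi_R(m)\to\psi(m)$ as $R\to\infty$. Take a cube $Q\subset Q_\ell$ of side $\ell-O(R)$, at distance more than $R+1$ from $Q_\ell^c$. Consider the homomorphisms on $Q$ bounded by $R$. After translating $Q$ by $e_1$ if necessary, those with the parity of $\chi$ carry at least half of their total weight. Each of them extends to an element of $\Hom(\Lambda_\ell)$ bounded by $R$, namely $\max(\phi^-,\min(\phi^+,\chi))$, where
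$$
\phi^+_x=\min_{y\in Q}(\phi_y+|x-y|_1),\qquad\phi^-_x=\max_{y\in Q}(\phi_y-|x-y|_1).
$$
For fixed $R$ the extension costs a factor $e^{-O(\ell^{d-1})}$. This proves the claim.

\emph{Step 3: the variance.} Jensen's inequality, Step 2 and \eqref{eq:psi} give
$$
\limsup_\ell\frac1{|\Lambda_\ell|}\sum_{y\in\Lambda_\ell}\E_{\Lambda_\ell,m}\,\phi_y^2\leq C,\qquad0<m\leq1 .
$$
Fix $\Lambda$ and $x$. For asymptotically half of the sites $y$, the vector $y-x$ is even and $\Lambda+y-x\subset\Lambda_\ell$. So \eqref{eq:FKG} gives $\E_{\Lambda,m}\phi_x^2\leq2C$. Letting $m\to0$ proves the first assertion.

\emph{Step 4: colourings.} By \eqref{eq:FKG} and Step 3, the law of $|\phi_x|$ under $\PP_{\Delta_n}$ converges, and its limit depends only on the parity of $x$. Put $c=\phi\bmod3$, and let $\kappa=\lim_n\PP_{\Delta_n}(c_x=0)$ for even $x$.

We use the two-colour clusters of \cite{WSK}. Let $\mathcal C$ be the set of sites joined to $\Delta_n^c$ by a path coloured in $\{0,1\}$. On $\mathcal C$ we have $\phi=\chi$, and the outer neighbours of $\mathcal C$ have colour $2$. Exchanging the colours $0$ and $1$ outside $\mathcal C$ is thus an involution on colourings which preserves $\mathcal C$. Together with the symmetry $\phi\mapsto-\phi$ on $\Delta_n$, it shows that for even $x\in\Delta_n$,
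$$
\PP_{\Delta_n}(x\in\mathcal C)=\PP_{\Delta_n}(c_x=0)-\PP_{\Delta_n}(c_x=1)\longrightarrow\frac{3\kappa-1}2 .
$$
Hence $\kappa\geq1/3$. Suppose that $\kappa=1/3$. Every odd site of $\mathcal C$ has an even neighbour in $\mathcal C$, so $\mathcal C$ avoids any given finite set with probability tending to $1$.

When $0\notin\mathcal C$, let $\mathcal D$ be the component of $0$ in $\mathcal C^c$, and let $\partial\mathcal D$ be the set of its sites adjacent to $\mathcal C$. Let $\phi^*$ be the homomorphism associated with the exchanged colouring. The exchange reverses all increments in $\mathcal D$, so $\phi+\phi^*$ is constant on $\mathcal D$. On $\partial\mathcal D$, both functions equal $2$ at even sites and $-1$ at odd sites. Therefore $\partial\mathcal D$ has a single parity, and $\phi$ equals a constant $a\in\{2,-1\}$ on it.

Given $\mathcal C$, the function $\phi-a$ is then a uniform homomorphism on $\mathcal D\setminus\partial\mathcal D$ with zero boundary values. In particular it is centred. Either this set or its image under $x_1\mapsto1-x_1$ is an even domain $\Lambda'$, and this reflection exchanges $0$ and $e_1$.

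Set $M(\Lambda)=\E_\Lambda(\phi_0^2+\phi_{e_1}^2)$, and fix an even domain $\Lambda$ containing $0$ and $e_1$. With probability tending to $1$ we have $\Lambda'\supset\Lambda$. On this event, by \eqref{eq:FKG},
$$
\E_{\Delta_n}\big(\phi_0^2+\phi_{e_1}^2\mid\mathcal C\big)=2a^2+M(\Lambda')\geq2+M(\Lambda).
$$
It follows that $\sup M\geq2+\sup M$, which contradicts Step 3.
\end{proof}

\subsection{The case of continuous symmetries}
Finally, let $S$ be the unit sphere of $\R^N$, $N\geq2$, with its uniform measure $\rho$. Let $U:[-1,1]\to[0,+\infty]$ be measurable, with $U(t)\to U(1)=0$ as $t\to1$, and with $\inf_{t\leq1-\delta}U(t)>0$ for each $\delta\in(0,2]$. The case $U(t)=1-t$ is the one treated in \cite{FSS}.

\begin{theo}\label{theo:ON}
Let $d\geq3$. In each of the following cases there is a translation-invariant Gibbs measure under which $\sigma_0$ has non-zero mean:
\begin{enumerate}[(a)]
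\item $w(s,t)=e^{-\beta U(s\cdot t)}$, with $\beta$ large enough;
\item $w(s,t)=\mathbf 1_{|s-t|\leq\delta}$, with $0<\delta\leq\delta_d$, where $\delta_d>0$ depends only on $d$.
\end{enumerate}
\end{theo}

\begin{proof}
Let $\mu$ be given by Theorem \ref{theo:main}. Summing \eqref{eq:d3} over the $N$ coordinates gives
$$
\mu(|\bar\sigma|^2)\geq1-C_d\,\mu\big(|\sigma_{e_1}-\sigma_0|^2\big).
$$
In case (b) the last expectation is at most $\delta^2$.

In case (a), restricting all spins to a small cap shows that $p=o(\beta)$ as $\beta\to\infty$. Fix $\delta\in(0,2]$ and a real $u$ with $0<u\leq\inf_{t\leq1-\delta}U(t)$. Let $X$ be $\beta u$ times the number of edges of $Q$ with $\sigma_x\cdot\sigma_y\leq1-\delta$. Then $\int e^Xd\gamma_Q\leq1$, and letting $Q$ grow in \eqref{eq:equil} yields
$$
d\,\beta u\;\mu(\sigma_0\cdot\sigma_{e_1}\leq1-\delta)\leq-p .
$$
Hence $\mu(|\sigma_{e_1}-\sigma_0|^2)\to0$ as $\beta\to\infty$.

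In both cases $\mu(|\bar\sigma|^2)>0$, so the event $\{\bar\sigma\cdot e>0\}$ has positive probability for some unit vector $e$. By the pointwise ergodic theorem it may be taken to be a translation-invariant tail event. Conditioning $\mu$ on it gives the required Gibbs measure.
\end{proof}

\end{document}
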